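# Total collapse, growth rates and the blow-up profile for the Keller–Segel system with local sensing

Claude

*Autonomous unpublished manuscript*

**Abstract.** The planar chemotaxis system with motility $e^{-v}$ has solutions that blow up in infinite time. We determine how they blow up, in both the parabolic–elliptic and the fully parabolic case. In any smooth bounded domain, every unbounded solution of mass $M\notin4\pi\mathbb N$ concentrates its entire mass on a fixed finite set, and its signal grows like $\log t$. Thus the mass quantization of the classical Keller–Segel system fails. We find the exact algebraic blow-up rate for all unbounded solutions with $4\pi<M<8\pi$, and for all unbounded radial solutions with $M>8\pi$. The latter converge, after rescaling, to an explicit non-stationary profile given by a conical Ricci soliton.

## 1. Introduction and results

Let $\Omega\subset\mathbb R^2$ be a smooth bounded domain and let $\varepsilon\ge0$. We study

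$$u_t=\Delta(ue^{-v}),\qquad \varepsilon v_t=\Delta v-v+u,\qquad \partial_{\mathbf n}u=\partial_{\mathbf n}v=0\ \text{ on }\partial\Omega. \tag{1.1}$$

The data are $0\le u_0\in C(\overline\Omega)$, with mass $M=\int_\Omega u_0>0$, and, if $\varepsilon>0$, $0\le v_0\in W^{1,\infty}(\Omega)$. The system has the same Lyapunov functional as the classical Keller–Segel system:

$$E=\int(u\log u-uv)+\tfrac12\|v\|_{H^1}^2,\qquad -\frac{dE}{dt}=4\big\|\nabla\sqrt{ue^{-v}}\big\|_2^2+\varepsilon\|v_t\|_2^2. \tag{1.2}$$

### Previous results

For $\varepsilon=0$, Fujie and Jiang [1] proved that all solutions are global and satisfy $v\le C(1+t)$. They showed that solutions are bounded if $M<4\pi$ ($M<8\pi$ for radial solutions in a disc), and that unbounded radial solutions exist for $M\in(8\pi,\infty)\setminus4\pi\mathbb N$. Global existence and the critical mass phenomenon for $\varepsilon>0$ are in [2–5]. These works prove unboundedness by contradiction, so they give no rate or profile.

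The most precise description known to me is due to Soga [6], for radial solutions with $\varepsilon=1$. He shows that $u(t_k)\rightharpoonup m\delta_0+f$ along some sequence of times, with $m\ge8\pi$ and $f\in L^1$. If $M>8\pi$ and $E$ is bounded below, one can take $m=M$. He states two open problems: whether $m=8\pi$, and whether $E$ can stay bounded below along an unbounded solution.

For comparison, infinite-time collapses of the classical parabolic–elliptic Keller–Segel system have mass exactly $8\pi$, or $4\pi$ on the boundary (Senba–Suzuki [7]).

### New results

Call a solution *non-resonant* if $M\notin4\pi\mathbb N$, or if it is radial in a disc and $M\ne8\pi$. We write $f\asymp g$ if $f/g$ lies between two positive constants.

**Theorem 1 (total collapse).** *Every solution satisfies $\|v(t)\|_\infty\le C\log(2+t)$. There is $E_*=E_*(\Omega,M)$ such that a non-resonant solution is bounded if and only if $E(t)\ge E_*$ for all $t$. Every unbounded non-resonant solution has the following properties as $t\to\infty$.*

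1. *$\|v(t)\|_\infty\asymp-E(t)\asymp\log t$, and $\|u(t)\|_\infty\ge t^c$ for some $c>0$.*
2. *There is a finite nonempty set $S=\{x_i\}\subset\overline\Omega$ such that $u(t)\to0$ locally uniformly in $\overline\Omega\setminus S$, and $v$ is locally bounded there. Thus*
$$u(t)-\sum_i m_i(t)\delta_{x_i}\rightharpoonup0,\qquad\sum_i m_i(t)=M.$$
*Moreover, $\liminf m_i(t)>4\pi$ at interior points and $\liminf m_i(t)>2\pi$ at boundary points.*
3. *$8\pi\,\#(S\cap\Omega)+4\pi\,\#(S\cap\partial\Omega)<M$.*

For radial solutions $S=\{0\}$. This answers both of Soga's questions for every $M>8\pi$: the energy always tends to $-\infty$, and $u(t)\rightharpoonup M\delta_0$ without passing to a subsequence.

**Theorem 2 (exact rates).** *Consider an unbounded non-resonant solution with $S=\{x_0\}$. Put $m=M$ if $x_0\in\Omega$ and $m=2M$ if $x_0\in\partial\Omega$. Assume that $m<16\pi$ or that the solution is radial. Then, with $\lambda=t^{-2\pi/(m-4\pi)}$, uniformly in $\Omega$ for large $t$,*

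$$v(x,t)=\frac m{2\pi}\log\frac1{\lambda+|x-x_0|}+O(1),\qquad u(x,t)\le\frac C{(\lambda+|x-x_0|)^2}.$$

*Furthermore,*

$$\|u(t)\|_\infty\asymp t^{\frac{4\pi}{m-4\pi}},\qquad E(t)=-\frac{M(m-8\pi)}{2(m-4\pi)}\log t+O(1).$$

By Theorem 1(3), this applies to **every unbounded solution in every domain when $4\pi<M<8\pi$**. Such a solution collapses to one boundary point, and $\|u(t)\|_\infty\asymp t^{2\pi/(M-2\pi)}$.

To state the profile, let $M>8\pi$ and $\mu=M/2\pi$. Define $\kappa>0$ and $\Phi:[0,1]\to[0,\infty)$ by

$$\frac1\kappa-\frac1{e^\kappa-1}=\frac2\mu,\qquad\Phi(\xi)=\frac\mu\kappa\Big(\xi-\frac{e^{\kappa\xi}-1}{e^\kappa-1}\Big).$$

The left side of the first equation decreases from $1/2$ to $0$, so $\kappa$ exists and is unique. Let $r\xi_*'(r)=\Phi(\xi_*(r))$ with $\xi_*(1)=1/2$, and set

$$U_M(y)=-|y|^{-2}(\Phi\Phi'')(\xi_*(|y|)).$$

This function has mass $M$ and satisfies $U_M\asymp(1+|y|)^{-\mu}$.

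**Theorem 3 (universal profile).** *Let $\Omega$ be a disc centred at $0$ and let $M>8\pi$. There is $c_*=c_*(\Omega,M)>0$ such that every unbounded radial solution satisfies*

$$\big\|\lambda^2u(\lambda\,\cdot,t)-U_M\big\|_{L^1\cap L^\infty(\Omega/\lambda)}\to0,\qquad\lambda=c_*t^{-2\pi/(M-4\pi)}.$$

**Proposition 4 (collapse occurs near any point).** *Let $M\notin4\pi\mathbb N$ and $r>0$. Suppose $x_*\in\Omega$ and $M>8\pi$, or $x_*\in\partial\Omega$ and $M>4\pi$. For a nonempty open set of data of mass $M$, the solution is unbounded and $S\subset B_r(x_*)$. In a disc, unbounded radial solutions exist for every $M>8\pi$.*

For resonant masses we prove only the logarithmic upper bound. Outside the hypotheses of Theorem 2 we do not determine the exact exponent. When $S$ has several points, we do not prove that the weights $m_i(t)$ converge.

### Method and quoted results

We start from the identity of Fujie and Jiang [1, 2] for $\partial_t(1-\Delta)^{-1}u$. It yields a new time variable in which the normalized density $e^v/\int e^v$ is comparable to an average of $u$ over the future.

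Near a collapse the dynamics becomes a two-dimensional Ricci flow, and $U_M$ is the curvature density of a shrinking soliton with one cone point; see [8] for these solitons. Related flows were studied by Hsu [9] and Castéras [10]. Section 3 adapts the blow-up analysis of Brezis–Merle and Li–Shafrir [11].

Besides global existence and standard linear theory, we use the following results.

* **(CL)** [12] If $-\Delta\Psi=e^\Psi$ in $\mathbb R^2$ and $\int e^\Psi<\infty$, then $\int e^\Psi=8\pi$.
* **(MT)** [13] On a closed surface, $\log\int e^g\le\frac1{16\pi}\|\nabla g\|_2^2+C\|g\|_1+C$.
* **(HLS)** For probability densities $n$, $\int n\log n\ge2\iint\log\frac1{d(x,y)}\,n(x)n(y)-C$. In the plane this is [14]. On a closed surface it is the dual form of (MT).
* **(GN)** [15] In $\mathbb R^2$, $\pi\int g^6\le\int|\nabla g|^2\int g^4$.
* The interior Hölder estimate of Krylov–Safonov [16] for uniformly parabolic equations with bounded coefficients.
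* Brandt's interior Schauder estimate [17]. It bounds the spatial $C^{2,\alpha}$ norm when the coefficients and source are $C^\alpha$ in space, uniformly in time.

## 2. Preliminaries

Solutions are smooth and positive for $t>0$. After a time shift we may assume the same of the data.

### 2.1 Doubling and potential estimates

Glue two copies of $\overline\Omega$ along the boundary to obtain a closed Riemann surface $\Sigma$. Boundary charts are obtained by conformal flattening and reflection. The doubled Euclidean metric is a positive Lipschitz multiple of a smooth conformal metric.

Integrals and $\Delta$ refer to the doubled Euclidean metric. The distance $d$ and balls refer to the smooth metric, which we choose invariant under the reflection, and under rotations for a disc. The even extensions of $u,v$ solve (1.1) on $\Sigma$, with mass $\hat M=2M$. We work on $\Sigma$ until Section 5; this multiplies $E$ by two.

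Put

$$A=1-\Delta,\quad V=A^{-1}u,\quad z=ue^{-v},\quad a=\int e^V,\quad\ell=\max V,\quad p=\hat M/2\pi.$$

The Green function of $A$ is nonnegative and equals $\frac1{2\pi}\log\frac1d+O(1)$. In particular, $V$ is bounded in every $L^q$ with $q<\infty$. For $0<r\le\operatorname{diam}\Sigma$, define

$$V_r(x)=\frac1{2\pi}\int\log\frac1{\max\{d(x,y),r\}}\,u(y)\,dy,\qquad Q_r(x)=r^2e^{V_r(x)}.$$

For $x'\in B_{2r}(x)$ we have

$$V(x')=V_r(x)+\frac1{2\pi}\int\log_+\frac r{d(x',y)}\,u(y)\,dy+O(1). \tag{2.1}$$

Consequently,

$$V\ge V_r(x)-C\ \text{ on }B_{2r}(x),\qquad\int_{B_r(x)}|V-V_r(x)|\le Cr^2,\qquad Q_r\le Ca. \tag{2.2}$$

Differentiation gives

$$r\partial_r\log Q_r(x)=2-\frac1{2\pi}\int_{B_r(x)}u. \tag{2.3}$$

Let $F\subset B_{2r}(x)$, $0<\theta\le1$ and $q>0$. If the $\theta r$-neighbourhood of $F$ carries $u$-mass at most $m'<4\pi/q$, then

$$\int_Fe^{qV}\le C_{q,m'}\,\theta^{-qp}\,r^2e^{qV_r(x)}. \tag{2.4}$$

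Indeed, the mass outside that neighbourhood contributes at most $p\log(1/\theta)$ to the integral term in (2.1). For the rest, use Jensen's inequality and the integrability of $d^{-qm'/2\pi}$.

Taking $F=\Sigma$ and $q$ small gives $a\le Ce^{(1-q)\ell}$. Hence

$$e^{q\ell}\le Ce^\ell/a. \tag{2.5}$$

Completing the square and applying Jensen's inequality also give

$$E=\int u\log(ue^{-V})+\tfrac12\int uV+\tfrac12\|v-V\|_{H^1}^2\ \ge\ \tfrac12\|V\|_{H^1}^2-\hat M\log\frac a{\hat M}. \tag{2.6}$$

### 2.2 Comparison of $v$ and $V$

Applying $A^{-1}$ to $u_t=\Delta z$ gives the Fujie–Jiang identity $V_t=A^{-1}z-z$. Write $V^0=A^{-1}u_0$.

If $\varepsilon=0$, then $v=V$. If $\varepsilon>0$, let $\mathcal P=\varepsilon\partial_t+A$ and solve $\mathcal PY=\varepsilon z$ with $Y(0)=0$. Since $\mathcal P(V-v)=\varepsilon V_t$,

$$V-v=e^{-tA/\varepsilon}(V^0-v_0)+A^{-1}Y-Y. \tag{2.7}$$

A direct computation gives

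$$\mathcal P(Y+\varepsilon e^{-v})=\varepsilon(1+v-|\nabla v|^2)e^{-v}\le\varepsilon(1+v)e^{-v}\le\varepsilon. \tag{2.8}$$

The maximum principle yields $0\le Y\le\varepsilon$. Thus $|V-v|\le C$ in all cases.

### 2.3 The intrinsic time

Let $Z=\int_0^tz$ and $W=A^{-1}Z$, and let $\sigma(t)$ be their common mean value. Then

$$V=V^0+W-Z,\qquad\Delta Z=u-u_0,\qquad0\le\sigma'\le C.$$

Since $\Delta W=V-V^0$ is bounded in $L^4$, we have $\|W-\sigma\|_{C^1}\le C$. Define

$$\rho=e^{V-W}=e^{V^0-Z},\quad b=\int\rho,\quad\tau=-\log b,\quad\nu=\frac\rho b,\quad\tilde u=\frac{z\rho}{\int z\rho}.$$

The function $\rho$ decreases in time, because $-\rho_t=z\rho=ue^{V-v-W}$. These formulas give

$$\rho\asymp e^{V-\sigma},\quad\nu\asymp\frac{e^V}a,\quad\tilde u\asymp u,\quad\frac{d\tau}{dt}\asymp\frac1a,\quad\sigma=\tau+\log a+O(1). \tag{2.9}$$

The constants depend only on $\Omega,M,\varepsilon$ and a bound for $\|v_0-V^0\|_\infty$. Monotonicity of $\rho$ implies

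$$V(t')\le V(t)+\sigma(t')-\sigma(t)+C\qquad(t'\ge t). \tag{2.10}$$

We use $t$ and $\tau$ interchangeably as time variables. We have

$$\partial_\tau\nu=\nu-\tilde u,\qquad\nu(\tau+s)\le e^s\nu(\tau)\quad(s\ge0). \tag{2.11}$$

Together with (2.5), this gives $\ell\le C(1+|\tau|)$. If $\tau$ stayed bounded, then $a$ would be bounded and $d\tau/dt\ge c$, a contradiction. Hence $\tau\to\infty$ and $b\to0$. Integrating (2.11) gives the averaging formula

$$\boxed{\ \nu(\tau)=\int_0^\infty e^{-s}\,\tilde u(\tau+s)\,ds.\ } \tag{2.12}$$

In particular, for every function $\varphi\ge0$ and every $\tau$,

$$\int\varphi\,u(\tau')\le C\int\varphi\,\nu(\tau)\quad\text{for some }\tau'\in[\tau,\tau+1]. \tag{2.13}$$

**Lemma 2.1.** *Let $I=\int\nu^{3/2}$. Then $\|\nu(\tau+1)\|_\infty\le CI(\tau)^2$.*

*Proof.* Fix $x$. Put $r=c/I(\tau)$ and $\varphi=\log_+(r/d(x,\cdot))$. Hölder's inequality gives $\int\varphi\nu(\tau)\le CI^{2/3}r^{2/3}\le C$. At the time supplied by (2.13), formulas (2.1) and (2.2) give $e^{V(x)}\le Car^{-2}$. Now apply (2.11). ∎

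### 2.4 Local regularity

**Lemma 2.2.** *Let $K\ge1$ and $\Lambda\ge0$. Let $r$ be at most a fixed small radius, and suppose $T=r^2e^\Lambda/K\le t$. Assume that*

$$|V-\Lambda|\le K\ \text{ on }B_r(x)\times[t-T,t],\qquad\sigma(t)-\sigma(t-T)\le K.$$

*Then $r^2u(x+r\,\cdot,t)$ is bounded in $C^\alpha$ on the rescaled ball $B_{r/2}(x)$. The bound and $\alpha>0$ depend only on $K$ and the solution.*

*Proof.* Rescale space by $r$ and time by $T$. The function $Z=\sigma-V+O(1)$ has bounded oscillation on the cylinder. Its equation

$$Z_t=e^{-v}(\Delta Z+u_0)$$

becomes uniformly parabolic with bounded source. By Krylov–Safonov, $Z$ is Hölder continuous in smaller cylinders. Thus $V=V^0+W-Z$ is Hölder in space, uniformly in time.

The same holds for $v$ when $\varepsilon>0$. To see this, take subcylinders of duration $r^2/4K$ and rescale them parabolically by $r$. Solve $\varepsilon\psi_t-\Delta\psi=V-\Lambda$ there, with zero parabolic boundary values. Brandt's estimate bounds $\Delta\psi$ locally in the spatial Hölder norm. The locally bounded function $v-\Lambda+\Delta\psi$ solves the heat equation with bounded source $r^2(V-v)$, so it is Hölder too.

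We can now apply Brandt's estimate to the equation for $Z$. Since $u=\Delta Z+u_0$, the lemma follows. ∎

## 3. A lower bound for the dissipation

**Proposition 3.1.** *In the non-resonant cases there are $\ell_*,c>0$, depending only on $\Omega$ and $M$, with the following property. For every even pair $(u,v)$ of class $C^2$ with $u>0$ and $\int u=\hat M$, radial in the radial case,*

$$\ell\ge\ell_*\quad\Longrightarrow\quad a\big(\|\nabla\sqrt z\|_2^2+\|Av-u\|_2^2\big)\ge c.$$

*Proof.* Suppose that $\ell_j\to\infty$ along a sequence for which the product tends to zero. Since $a_j\ge|\Sigma|$, we have $v_j-V_j\to0$ uniformly. Put $h_j=\sqrt{a_jz_j}$. Then

$$u_j=h_j^2e^{v_j}/a_j,\qquad e_j:=\|\nabla h_j\|_2\to0.$$

By a *limit* we mean a subsequential weak limit $\mathfrak m$ of the measures $u_j$. It is taken either on $\Sigma$, or on $\mathbb R^2$ after dilating a conformal chart about points $x_j$ by factors $r_j^{-1}\to\infty$.

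**Step 1: structure of limits.** Consider a rescaled limit, and let $P$ be its finite set of atoms of mass at least $1$. The rescaled density is $g_j^2e^{\Psi_j}$, where

$$\Psi_j=v_j-V_{j,r_j}(x_j),\qquad g_j=\big(Q_{r_j}(x_j)/a_j\big)^{1/2}h_j.$$

By (2.2) and (2.3), $\Psi_j$ is locally bounded below and bounded in $L^1_{\rm loc}$. Its Laplacian is also bounded in $L^1_{\rm loc}$. Along a subsequence, $\Psi_j\to\Psi$ in $L^1_{\rm loc}$ and almost everywhere, with $-\Delta\Psi=\mathfrak m$.

The mass bound makes $g_j$ bounded in $L^2_{\rm loc}$, and $\|\nabla g_j\|_2\le Ce_j$. Hence $g_j$ converges to a constant $g$ in every $L^q_{\rm loc}$. By (2.4), $e^{\Psi_j}$ is bounded in $L^4_{\rm loc}$ away from $P$. The densities are therefore bounded in $L^2_{\rm loc}$ away from $P$, and $\mathfrak m=g^2e^\Psi$ there.

The same argument applies on $\Sigma$, with $\Psi_j=v_j$, $g_j=\sqrt{z_j}$ and $A\Psi=\mathfrak m$. By (CL), a nonzero rescaled limit with $P=\emptyset$ has mass $8\pi$.

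**Step 2: every atom has mass at least $8\pi$.** Take a small closed ball $B$ around an atom, containing no other atom. Among balls with centre in $B$ and $u_j$-mass $1/2$, choose one of least radius. These balls shrink to the atom. The limit at their scale is nonzero and has $P=\emptyset$, so it has mass $8\pi$.

It follows that $e^\Psi\ge c|y-y_0|^{-4}$ near an atom $y_0$, which forces $g=0$. Thus a limit with an atom is purely atomic.

**Step 3: no mass is lost between scales.** Consider an atom of mass $m$ in a limit at scale $R_j$, where $R_j=1$ for the limit on $\Sigma$. Choose a smallest ball $B_{r_j}(x_j)$ with centre in $B$ and mass $m-\frac12$. These balls shrink to the atom, and $r_j/R_j\to0$. We claim that the limit $\mathfrak m'$ at scale $r_j$ has total mass $m$.

For a small fixed $\delta$ and large $j$, the mass in $B_{4\delta R_j}(x_j)\setminus B_{r_j}(x_j)$ is at most $1$. Fix $K\ge2$. For $s_i=2^iKr_j\le\delta R_j$, put $F_i=B_{2s_i}(x_j)\setminus B_{s_i}(x_j)$.

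The enclosed mass exceeds $6\pi$, so (2.3) gives $Q_{s_i}\le2^{-i}Q_{s_0}$. Let $\bar h$ be the mean of $h_j$ on $F_0$. Chaining Sobolev–Poincaré inequalities gives

$$\Big(|F_i|^{-1}\int_{F_i}h_j^4\Big)^{1/4}\le\bar h+C(i+1)e_j.$$

Apply (2.4) with $q=2$, and then (2.2):

$$\int_{F_i}u_j\le C2^{-i}\frac{Q_{s_0}}{a_j}\big(\bar h^2+(i+1)^2e_j^2\big)\le C2^{-i}\Big(\int_{F_0}u_j+(i+1)^2e_j^2\Big).$$

Sum over $i$, let $j\to\infty$, and then let $K\to\infty$. The right side tends to zero because $\mathfrak m'$ is finite. This proves the claim.

By minimality of $r_j$, the measure $\mathfrak m'$ is not a single atom. So either $m=8\pi$, or $m$ is the sum of the masses of at least two atoms, each at most $m-8\pi$. Induction on $\lfloor m/8\pi\rfloor$ shows that every atom of every limit has mass in $8\pi\mathbb N$.

**Step 4: conclusion.** The limit on $\Sigma$ has an atom, since otherwise $u_j$ would be bounded in $L^2$ and $\ell_j$ would be bounded. Hence $\hat M\in8\pi\mathbb N$, that is, $M\in4\pi\mathbb N$.

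In the radial case the atoms are the two centres, each of mass $M$. Use the centred ball of mass $M-\frac12$ in Step 3. Then $\mathfrak m'$ is radial, has mass $M$, and is not a Dirac mass at the origin. It cannot be purely atomic, so $M=8\pi$. Both conclusions contradict non-resonance. ∎

## 4. Proof of Theorem 1 and Proposition 4

### 4.1 Growth estimates

First let $M$ be arbitrary. By (2.6), $\|V\|_{H^1}^2\le2\hat M\log a+C$. Hence (MT) gives $I\le Ca^C$. Since $\sigma$ increases, (2.9) gives $a(\tau)\le Ca(\tau+1)$. Lemma 2.1 now shows that $\|\nu\|_\infty^\gamma\le Ca$ for some $\gamma>0$. By (2.11), for almost every $t$,

$$\frac d{dt}\|\nu\|_\infty^\gamma\le\frac Ca\|\nu\|_\infty^\gamma\le C.$$

Together with (2.5), this proves $\ell\le C\log(2+t)$.

Now assume non-resonance. Proposition 3.1, (1.2) and (2.9) give

$$dE/d\tau\le-c\quad\text{whenever }\ell\ge\ell_*. \tag{4.1}$$

By (2.6), there is $E_*(\Omega,M)$ such that $\ell\le\ell_*$ implies $E\ge E_*$.

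Suppose $E\ge E_*$ for all time. Then $\{\tau:\ell\ge\ell_*\}$ has finite measure, so every late unit interval contains a time with $\ell<\ell_*$. By (2.11) and (2.5), $\ell$ is bounded. Lemma 2.2 then bounds $u$.

Otherwise (4.1) holds from some time on, and for large $\tau$,

$$c\tau\le-E\le C\log a\le C\ell\le C\tau. \tag{4.2}$$

Since $dt\asymp a\,d\tau$, it follows that $\tau\asymp\log t$. Formula (2.1) with $r=\|u\|_\infty^{-1/2}$ gives $\ell\le\frac p2\log\|u\|_\infty+C$. This proves the dichotomy and part (1). From now on the solution is unbounded.

### 4.2 The set $S$

For an open set $D$, write $D^r=\{x\in D:d(x,\Sigma\setminus D)>r\}$.

**Lemma 4.1.** *There are $\eta_0,C_0>0$ and $E_{**}<E_*$ with the following property. If $E(\tau)\le E_{**}$ and $\int_D\nu(\tau)\le\eta_0$, then*

$$\int_{D^r}\nu(\tau')\to0\quad\text{as }\tau'\to\infty,\qquad r=C_0e^{E(\tau)/(2p\hat M)}.$$

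*The constants have the same dependence as those in (2.9).*

*Proof.* For small $\eta_0$, (2.13) gives a time in $[\tau,\tau+1]$ with $\int_Du\le1$. Put $s=e^{E(\tau)/(2p\hat M)}$. At that time (2.4) gives $\int_{D^s}e^V\le Cs^{-p}$, while (2.6) gives $a\ge cs^{-2p}$. Hence

$$\int_{D^s}\nu(\tau+1)\le Cs^p\le\eta_0,$$

provided $E_{**}$ is sufficiently negative. Iterate this step. By (4.1), the successive values of $s$ decrease geometrically, so their sum is at most $C_0s$. Intermediate times are covered by (2.11). ∎

By (4.2), we can fix $\beta\in(0,1)$ and $\tau_0$ such that, for $\tau\ge\tau_0$,

$$E\le E_{**},\qquad C_0e^{E/(2p\hat M)}\le\tfrac12e^{-\beta\tau},\qquad a\ge e^{2p\beta\tau}.$$

Define

$$S=\Big\{x\in\Sigma:\int_{B(x,e^{-\beta\tau})}\nu(\tau)>\eta_0\ \text{ for all }\tau\ge\tau_0\Big\}.$$

This set has at most $1/\eta_0$ points and shares the symmetries of the solution. By Lemma 4.1, every other point has a neighbourhood whose $\nu$-mass tends to zero. Thus

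$$\int_F\nu\to0\quad\text{for every compact }F\subset\Sigma\setminus S. \tag{4.3}$$

In particular, $S\neq\emptyset$. The set in Theorem 1 is $S\cap\overline\Omega$.

There is $\delta\in(0,1)$ such that, for every $x_i\in S$ and all large $\tau$,

$$\int_{B(x_i,2e^{-\beta\tau})}u\ge2\pi(2+\delta). \tag{4.4}$$

Indeed, if this fails, (2.4) with $q=1/(1+\delta)$ and $r=e^{-\beta\tau}$ gives

$$ce^{2p\beta\tau}\le\int_{B_r(x_i)}e^V\le Ce^{\delta\ell}e^{p\beta\tau}.$$

Since $\ell\le C\tau$, this is impossible for small fixed $\delta$ and large $\tau$.

Fix $R_*$ so that the balls $B_{8R_*}(x_i)$ are disjoint. By (2.3) and (4.4), for $2e^{-\beta\tau}\le r\le R\le R_*$,

$$\Big(\frac rR\Big)^p\le\frac{Q_R(x_i)}{Q_r(x_i)}\le\Big(\frac rR\Big)^\delta,\qquad cr^{-\delta}\le Q_r(x_i)\le Cr^{-p}. \tag{4.5}$$

### 4.3 Concentration at every large time

Formulas (2.12) and (4.3) show that $u$ concentrates on $S$ on average in $\tau$. To reach every large time we need two estimates.

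First, let $2e^{-\beta\tau}\le R_i<R_i'\le R_*/2$ and $\theta_i=\min\{1,R_i'/R_i-1\}$. If the mass of $u$ outside $\bigcup_iB_{R_i}(x_i)$ is at most $1$, then

$$\int_{\Sigma\setminus\bigcup_iB_{R_i'}(x_i)}e^V\le C\sum_i\theta_i^{-p}Q_{R_i}(x_i). \tag{4.6}$$

To prove this, apply (2.4) to $B_{2R_i}\setminus B_{R_i'}$, to the subsequent dyadic annuli up to radius $R_*$, and to the remaining region. Then sum using (4.5).

Second, put $\omega_i(r,t)=e^{-\sigma(t)}Q_r(x_i,t)$. For $t\le T$,

$$c\,\omega_i(r,T)\le\omega_i(r,t)\le C\big(\omega_i(r,T)+b(t)-b(T)\big). \tag{4.7}$$

For the first inequality, average $\log\rho(T)\le\log\rho(t)$ over $B_r(x_i)$ and use (2.2). For the second, (2.2) gives $\rho(t)\ge c\,\omega_i(r,t)/r^2$ on the whole ball. It also gives $\rho(T)\le C\omega_i(r,T)/r^2$ on at least half of the ball. Integrate $\rho(t)-\rho(T)$ over that half.

**Choice of scales.** Fix $R\in(0,R_*)$. Choose $N$ large, then $H$ large, and finally let $T\to\infty$. Constants below do not depend on $N,H,T$.

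Put $h_k=2^{-k}b(T)$, and define $t_k<T$ by $b(t_k)=b(T)+h_k$. Let $J$ be the last index with $h_J\ge He^{-\sigma(T)}$. By (2.9) and (4.2), $0\le J\le C\tau(T)$. Throughout $[t_0,T]$, estimates (4.5) and (4.6) apply at radii at least $r_*=4e^{-\beta\tau(T)}$.

For $0\le k\le J$, let $s_{ik}\in[r_*,R_*]$ solve $\omega_i(s_{ik},T)=h_k$. If $\omega_i(r_*,T)<h_k$, set $s_{ik}=0$ instead. Fix $\zeta\in(1,2^{1/p}]$ so close to $1$ that $\zeta^Jr_*\to0$ as $T\to\infty$, and put

$$r_{ik}=\max\{s_{ik},\zeta^kr_*\}.$$

By (4.5), for large $T$,

$$r_{i,k+1}\ge\zeta r_{ik},\qquad\omega_i(r_{ik},T)\le h_k,\qquad r_0:=H^{-2/\delta}\le r_{iJ}=s_{iJ}\le CH^{-1/p}.$$

With $\gamma=\delta/p<1$, define

$$R_{ik}^\gamma=r_0^\gamma+(Nr_{ik})^\gamma,\qquad D_k=\Sigma\setminus\bigcup_iB_{R_{ik}}(x_i).$$

These radii satisfy

$$\frac{R_{i,k+1}}{R_{ik}}-1\ge c\Big(\frac{Nr_{ik}}{R_{ik}}\Big)^\gamma,\qquad R_{iJ}\le CNr_{iJ}<R/2. \tag{4.8}$$

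**Induction.** We claim that

$$\int_{D_k}\rho(t_k)\le N^{-\delta/2}h_k\qquad(0\le k\le J). \tag{4.9}$$

For $k=0$ this follows from (4.3), since $R_{i0}\ge r_0$.

Assume (4.9) for some $k$. We have $-\rho_t=|b'|\tilde u$ and $b(t_k)-b(t_{k+1})=h_k/2$. Hence there is $t_k'\in[t_k,t_{k+1}]$ with

$$\int_{D_k}u(t_k')\le CN^{-\delta/2}\le1. \tag{4.10}$$

If $k<J$, monotonicity of $\rho$ and (4.5)–(4.8) give

$$\int_{D_{k+1}}\rho(t_{k+1})\le C\sum_i\Big(\frac{Nr_{ik}}{R_{ik}}\Big)^{-\delta}\Big(\frac{r_{ik}}{R_{ik}}\Big)^\delta\omega_i(r_{ik},t_k')\le CN^{-\delta}h_k.$$

For large $N$, this closes the induction.

**Passage to time $T$.** Put $t'=t_J'$. Since $\omega_i(r_{iJ},T)=h_J$, (4.7) gives

$$\frac{\omega_i(r_{iJ},t')}{\omega_i(R,t')}\le C\,\frac{\omega_i(r_{iJ},T)}{\omega_i(R,T)}.$$

Take logarithms and use (2.3). This yields

$$\log\frac R{R_{iJ}}\int_{B_{R_{iJ}}(x_i)}u(t')\le\log\frac R{r_{iJ}}\int_{B_R(x_i)}u(T)+C.$$

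Divide by $\log(R/r_{iJ})$, sum over $i$, and use (4.8) and (4.10):

$$\limsup_{T\to\infty}\int_{\Sigma\setminus\bigcup_iB_R(x_i)}u(T)\le CN^{-\delta/2}+C\frac{\log N}{\log H}.$$

Letting $H\to\infty$ and then $N\to\infty$ shows that $u(t)\to0$ in $L^1_{\rm loc}(\Sigma\setminus S)$.

### 4.4 End of the proof of Theorem 1

By (2.4), $e^{V(t)}$ is now bounded in $L^2_{\rm loc}(\Sigma\setminus S)$. Since $u\le-Ce^\sigma\rho_t$ and $\sigma'\le C$, we have pointwise

$$\int_t^{t+1}u\,ds\le Ce^{V(t)}.$$

The Green representation therefore bounds $\int_t^{t+1}V\,ds$ locally uniformly away from $S$. By (2.10), $V$ itself is locally bounded there. Lemma 2.2 upgrades the convergence $u\to0$ to locally uniform convergence. Together with (4.4), this proves part (2).

For part (3), take cutoffs $\chi_i$ with disjoint supports, equal to $1$ near $x_i$. The definition of $S$ gives $a\le C\int e^{\chi_iV}$. By (MT) and the $L^2$ bound on $V$, for every $\eta>0$,

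$$16\pi\,\#S\,\log a\le(1+\eta)\|\nabla V\|_2^2+C_\eta.$$

Since $E\to-\infty$, (2.6) forces $8\pi\,\#S\le\hat M$. Interior points of $\Omega$ are counted twice in $\Sigma$. Equality is excluded by non-resonance. ∎

### 4.5 Proof of Proposition 4

Choose $u_0$ of mass $M$, supported within distance $\lambda$ of $x_*$, with $u_0\le C\lambda^{-2}$. Take $v_0=V^0$. No time shift is needed for (2.9) or Lemma 4.1, so their constants are independent of $\lambda$.

Let $\mu=M/2\pi$ for interior $x_*$ and $\mu=M/\pi$ for boundary $x_*$. Then $\mu>4$, and on $\Omega$

$$V^0=-\mu\log(\lambda+|x-x_*|)+O(1).$$

Hence $E(0)\le\hat M(2-\mu/2)\log(1/\lambda)+C\to-\infty$ as $\lambda\to0$. Also, the initial $\nu$ concentrates at $x_*$ and its mirror image.

For small $\lambda$ the solution is therefore unbounded. Lemma 4.1, applied to the complement of small closed balls around these points, locates $S$. Its hypotheses persist under small perturbations of the data in $C^0\times W^{1,\infty}$. For radial solutions, use a centred radial $u_0$. ∎

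## 5. Proof of Theorem 2

If $x_0\in\partial\Omega$, we continue to integrate over $\Sigma$. If $x_0\in\Omega$, we now integrate over $\Omega$ and use Euclidean distance, renormalizing $a,b,\nu,\tilde u,E$ accordingly. In both cases the total mass is $m$. Put

$$\mu=m/2\pi>4,\qquad n=e^V/a,\qquad c_m=\tfrac m2(\mu-4).$$

By Theorem 1, $u$ and $n$ tend to zero uniformly away from $x_0$. Thus in both cases $A^{-1}f=\frac1{2\pi}\int\log(1/d)f+O(1)$ for $f=u$ and $f=n$. Section 2 therefore applies with $m$ in place of $\hat M$.

**Step 0: $V-v\to0$ uniformly.** Only $\varepsilon>0$ needs proof. For fixed small $r$ and large $t$, (4.4) gives $v\ge2\log(1/r)-C$ on $B_r(x_0)$. It follows that $\int z\to0$, and hence $\int Y\to0$. Parabolic regularity gives $Y\to0$ locally uniformly away from $x_0$.

The maximum principle for (2.8) on $B_r(x_0)$ now gives $\limsup_t\|Y\|_\infty\le Cr$. Let $r\to0$ and use (2.7).

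Since $W-\sigma$ is uniformly Lipschitz, we obtain, as $(x,t)\to(x_0,\infty)$,

$$\nu=(1+o(1))n,\qquad\tilde u=(1+o(1))\frac um,\qquad\frac{d\tau}{dt}=(1+o(1))\frac ma. \tag{5.1}$$

**Step 1: the length scale.** In this proof define

$$\lambda(\tau)^{-1}=\max_{\tau'\le\tau}I(\tau'),\qquad L=\log(1/\lambda).$$

Then $L\to\infty$. By (2.11), $0\le L(\tau+s)-L(\tau)\le3s/2$ for $s\ge0$. Lemma 2.1 gives $n\le C\lambda^{-2}$.

For $F=\{V>s\}$, the potential representation gives

$$s|F|\le\int_FV\le|F|\Big(\frac\mu2\log\frac1{|F|}+C\Big).$$

Thus $|F|\le Ce^{-2s/\mu}$, and so $a\le Ce^{(1-2/\mu)\ell}$. Combining this with $e^\ell\le Ca\lambda^{-2}$ yields

$$n\le C\lambda^{-2},\qquad\ell\le\mu L+C,\qquad\log a\le(\mu-2)L+C. \tag{5.2}$$

Write $\psi_y=\log_+(d(\cdot,y)/\lambda)$. Call $\tau$ *tight* if $\int\psi_y\,\nu(\tau)\le C$ for some $y$. In each use below, this constant is independent of $\tau$.

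**Step 2: consequences of tightness.** We show that if a large $\tau$ is tight, then

$$\log a\ge(\mu-2)L-C\ \text{ on }[\tau+1,\tau+3],\qquad E(\tau+3)\le-c_mL+C. \tag{5.3}$$

By (2.12), there are $\tau_1\in[\tau,\tau+1]$ and $\tau_2\in[\tau+2,\tau+3]$ at which $\int\psi_yu\le C$. At these times

$$V_\lambda(y)\ge\mu L-C,\qquad\int uV\ge m\mu L-C.$$

The second bound uses $\log(d(x,x')/\lambda)\le\psi_y(x)+\psi_y(x')+\log2$.

By (2.2), the lower bound for $a$ holds at $\tau_1$. It persists up to $\tau+3$, because $\sigma=\tau+\log a+O(1)$ increases. With (5.2), we also get $\sigma(\tau_2)-\sigma(\tau_1)\le C$.

Multiply $\Delta Z=u-u_0$ by $Z_t=z$ and integrate. Since $Z=\sigma-V+O(1)$,

$$\int_0^t\!\!\int zu=\int Zu_0+\tfrac12\int(Z-\sigma)(u-u_0)=m\sigma-\tfrac12\int uV+O(1).$$

The right side increases by at most $C$ between $\tau_1$ and $\tau_2$. Therefore

$$\int_{\tau_1}^{\tau_2}\Big(a\int zu\Big)d\tau'\le C.$$

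Also $\|v-V\|_{H^1}\le\varepsilon\|v_t\|_2$, so (1.2) and (4.2) give

$$\int_{\tau_1}^{\tau_2}\|v-V\|_{H^1}^2\,d\tau'\le C\tau e^{-c\tau}.$$

Choose a time at which both integrands are bounded. At that time, (2.6) and Jensen's inequality give

$$E\le m\log\int zu+\tfrac m2\ell+C\le-m\log a+\tfrac m2\mu L+C\le-c_mL+C.$$

This proves (5.3).

**Step 3: record times produce tight times.** Call $\tau$ a *record time* if $I(\tau)=1/\lambda(\tau)$. We show that every large record time is followed by a tight time within a bounded interval.

At a record time $I'\ge0$, so (2.11) gives $\int\tilde u\,\nu^{1/2}\le I$. Integrating by parts and using (5.1),

$$8\int|\nabla n^{1/4}|^2\le\int un^{1/2}\le\frac{m+o(1)}\lambda,\qquad\int n^{3/2}=\frac{1+o(1)}\lambda.$$

Fix a small $\eta>0$ and put $f=(n^{1/4}-\eta\lambda^{-1/2})_+$. Its support shrinks to $x_0$, so we may use a conformal chart in which the metric is $(1+o(1))|dy|^2$. Since $\int n=1$ and $\int n^{5/4}\le(\int n^{3/2})^{1/2}$,

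$$\int f^6\ge\frac{1-C\eta}\lambda,\qquad\int f^2\le\frac\lambda{\eta^2}.$$

Choose a cutoff $0\le\chi\le1$ in the unit disc with $\int\chi^6\ge(1-\eta)\int\chi^2$. Apply (GN) to $f\chi((\cdot-y)/K\lambda)$ and integrate in $y$. The cross term vanishes, leaving

$$\pi(1-\eta)\int f^6\le\Big(\sup_y\int_{|x-y|<K\lambda}f^4\Big)\Big(\int|\nabla f|^2+\frac{C_\eta}{K^2\lambda^2}\int f^2\Big).$$

For $K=K(\eta)$ large, some ball $B=B_{K\lambda}(y)$ therefore satisfies $\int_B\nu\ge8\pi/m-C\eta$. By (2.12) and (5.1), there is $\tau'\in[\tau,\tau+\log(1/\eta)]$ with

$$\int_Bu(\tau')\ge2\pi\mu_1,\qquad\mu_1=4-C\eta>2.$$

Work at time $\tau'$. For $r\ge2K\lambda$, (2.2) and (2.3) give $Q_r(y)\le Ca(\lambda/r)^{\mu_1-2}$. Put $F_r=B_{2r}(y)\setminus B_r(y)$.

*Radial case.* A ball of radius $K\lambda$ carrying a fixed amount of radial mass lies within $O(\lambda)$ of the origin. So we may take $y=0$ after enlarging $K$. Newton's theorem gives $V(x)=V_{|x|}(0)+O(1)$. Hence $\int_{F_r}n\le C(\lambda/r)^{\mu_1-2}$.

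*Case $m<16\pi$.* Choose $\eta$ so small that $\mu-\mu_1<\mu_1$. Then choose $q\in(2/\mu_1,1)$ with $q(\mu-\mu_1)<2$. The mass outside $B$ is at most $2\pi(\mu-\mu_1)$, so (2.4) and (5.2) give

$$\int_{F_r}n\le C\lambda^{2q-2}\int_{F_r}n^q\le C(\lambda/r)^{q\mu_1-2}.$$

In both cases, summing over dyadic $r$ shows that $\tau'$ is tight.

**Step 4: all large times are tight.** Fix a large constant $C_1$. Given a large $\tau$, choose a record time $\tau_r\le\tau-C_1$ with $L(\tau_r)=L(\tau-C_1)$. Steps 2 and 3 and monotonicity of $E$ give

$$E(\tau)\le-c_mL(\tau)+C. \tag{5.4}$$

For a lower bound, use (2.6) and the inequality $\frac12\|V\|_{H^1}^2\ge m\int nV-\frac{m^2}2\int nA^{-1}n$. Then apply (HLS) and $n\le C\lambda^{-2}$:

$$\begin{aligned}
E&\ge m\int n\log n-\frac{m^2}2\int nA^{-1}n-C\\
&\ge-c_m\iint\log\frac1{d(x,y)}\,n(x)n(y)-C\\
&\ge-c_mL+c_m\iint\log_+\frac{d(x,y)}\lambda\,n(x)n(y)-C.
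\end{aligned}$$

By (5.4), the last double integral is bounded. Hence every large $\tau$ is tight, with some centre $y(\tau)$. Using (5.2) and (5.3), we conclude that

$$E=-c_mL+O(1),\qquad a\asymp\lambda^{2-\mu}.$$

Now (4.1) gives $L(\tau+s)-L(\tau)\ge cs-C$. Integrating $dt\asymp a\,d\tau$, we obtain

$$t\asymp a\asymp\lambda^{2-\mu}. \tag{5.5}$$

Thus $\lambda$ is comparable to the scale in Theorem 2, and the formula for the energy on $\Omega$ follows.

Tightness and (2.11) give $d(y(\tau),y(\tau+1))\le C\lambda(\tau)$. Since $y(\tau)\to x_0$, summation gives $d(y(\tau),x_0)\le C\lambda(\tau)$. We may therefore take $y=x_0$.

**Step 5: pointwise estimates.** By tightness and (5.2), $n\ge c\lambda^{-2}$ on a fixed fraction of a ball $B_{K\lambda}(x_0)$. Formulas (2.2) and (5.5) then give $V_\lambda(x_0)\ge\mu L-C$. Equivalently,

$$\int\psi_{x_0}u\le C\quad\text{at all large times}. \tag{5.6}$$

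It follows that $V_r(x_0)=-\mu\log r+O(1)$ for $r\ge\lambda$.

Fix $x$ and put $r=\lambda+d(x,x_0)$. By (2.2), $V(x)\ge-\mu\log r-C$. For the reverse bound, observe that

$$\log_+\frac r{d(x,\cdot)}\le\log_+\frac\lambda{d(x,\cdot)}+\psi_{x_0}+C.$$

The right side has bounded integral against $\nu(\tau-1)$. By (2.13) and (2.1), $V(x)\le-\mu\log r+C$ at some time in $[\tau-1,\tau]$. Since $\sigma$ changes by $O(1)$ on this interval, (2.10) transfers the bound to time $\tau$. This proves the formula for $v$, and shows that

$$\nu(x,\tau)\asymp\lambda^{\mu-2}\big(\lambda+d(x,x_0)\big)^{-\mu}. \tag{5.7}$$

By (5.5), $\tau$, $\sigma$ and $L$ change by $O(1)$ on $[t/2,t]$, and $r^{2-\mu}\le Ct$. Lemma 2.2 therefore applies on $B_{cr}(x)$ with a uniform $K$. It gives $u(x,t)\le Cr^{-2}$. Finally, (5.6) implies $\|u\|_\infty\ge c\lambda^{-2}$. ∎

## 6. Proof of Theorem 3

Here $m=M$ and $x_0=0$.

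**Step 1: limiting solutions.** Let $\tau_j\to\infty$ and $\lambda_j=\lambda(\tau_j)$. Put

$$\nu_j(y,s)=\lambda_j^2\nu(\lambda_jy,\tau_j+s),\qquad u_j(y,s)=\lambda_j^2u(\lambda_jy,\tau_j+s).$$

We have $-\Delta\log\nu=u-V^0$. By (5.7), Lemma 2.2 and (2.11), the functions $\log\nu_j$ are locally bounded in $C^{2,\alpha}$ in space and locally uniformly Lipschitz in $s$.

By interpolation, a subsequence of $(\nu_j,u_j)$ converges locally uniformly on $\mathbb R^2\times\mathbb R$. By (5.1), the limit is a radial solution, smooth by parabolic regularity, of

$$\mathcal N_s=\mathcal N-U/m,\qquad U=-\Delta\log\mathcal N\ge0. \tag{6.1}$$

Estimates (5.6) and (5.7) give $\int U=m$ and $\int\mathcal N=1$. At each time, $\mathcal N$ satisfies (5.7) for some length scale, with uniform constants.

**Step 2: classification of the limits.** Set $\xi(r,s)=\int_{B_r}\mathcal N$, and regard $\phi=2\pi r^2\mathcal N$ as a function of $(\xi,s)\in(0,1)\times\mathbb R$. By (5.7),

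$$\phi\asymp\xi(1-\xi)\asymp\Phi,$$

uniformly in $s$. Moreover, $\phi_\xi=2-\frac1{2\pi}\int_{B_r}U$. Hence

$$g:=\phi_\xi-2+\mu\xi$$

is bounded and tends to zero at both endpoints.

Integrating (6.1) over $B_r$ gives $\xi_s=g/\mu$ at fixed $r$. Since $\partial_\xi\log r=1/\phi$, we obtain at fixed $\xi$

$$\mu\,\partial_s\log r=-\frac g\phi,\qquad\mu\,\partial_s\frac1\phi=\partial_\xi\Big(\kappa-\frac g\phi\Big). \tag{6.2}$$

The function $\Phi$ satisfies $\Phi'-\kappa\Phi=2-\mu\xi$. Thus $F=(\Phi-\phi)e^{-\kappa\xi}$ vanishes at both endpoints and satisfies $F_\xi=(\kappa\phi-g)e^{-\kappa\xi}$. Define

$$\mathcal H(s)=\int_0^1\Big(\frac\Phi\phi-1-\log\frac\Phi\phi\Big)e^{-\kappa\xi}\,d\xi.$$

This is nonnegative and bounded on $\mathbb R$. By (6.2),

$$\mu\mathcal H'=\int_0^1F\,\partial_\xi\Big(\kappa-\frac g\phi\Big)d\xi=-\int_0^1\frac{F_\xi^2}\phi\,e^{\kappa\xi}\,d\xi.$$

To justify this, first integrate over a compact subinterval of $(0,1)$ and over time. The boundary terms are $O(\phi+|g|)$, and they vanish in the limit by dominated convergence.

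Since $\phi$ is bounded, Hardy's inequality gives

$$\mathcal H\le C\int_0^1\frac{F^2}{\xi^2(1-\xi)^2}\,d\xi\le C\int_0^1F_\xi^2\,d\xi\le-C\mathcal H'.$$

A bounded nonnegative function on $\mathbb R$ with this property vanishes identically. Therefore $\phi=\Phi$, and (6.2) gives $\partial_s\log r=-\kappa/\mu$.

Let $\lambda_1(\tau)$ be the radius with $\int_{B_{\lambda_1}}\nu=1/2$. Then $\lambda_1\asymp\lambda$. Since the sequence $\tau_j$ was arbitrary, we have, locally uniformly,

$$\lambda_1^2u(\lambda_1\cdot)\to U_M,\qquad\lambda_1^2\nu(\lambda_1\cdot)\to\frac{\Phi(\xi_*(|y|))}{2\pi|y|^2},\qquad\frac{\lambda_1(\tau+s)}{\lambda_1(\tau)}\to e^{-\kappa s/\mu}. \tag{6.3}$$

By (5.6) and the pointwise bound on $u$, the first convergence also holds in $L^1\cap L^\infty$.

**Step 3: the constant $c_*$.** Let $G_0$ be the regular part at $(0,0)$ of the Neumann Green function of $A$ on $\Omega$. Then

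$$V(0,\tau)+\mu\log\lambda_1=\frac1{2\pi}\int u(x,\tau)\log\frac{\lambda_1}{|x|}\,dx+MG_0+o(1).$$

The left side is bounded. The integral over $|x|<K\lambda_1$ converges by (6.3). By (2.12) and (5.7), the remaining integral has absolute average $O(K^{2-\mu}\log K)$ on every $\tau$-interval of fixed length.

Thus the time translates of the left side converge boundedly in $L^1_{\rm loc}$ to a constant depending only on $\Omega$ and $M$. Since $a=e^{V(0,\tau)}/n(0,\tau)$, the translates of $a\lambda_1^{\mu-2}$ converge in the same sense to a constant $c_1(\Omega,M)>0$.

Finally, $dt=(1+o(1))\,a\,d\tau/M$ by (5.1). The bound $L(\tau)-L(\tau-s)\ge cs-C$ allows dominated convergence, and (6.3) gives

$$t\,\lambda_1^{\mu-2}\longrightarrow\frac{c_1}M\int_0^\infty e^{-\kappa(\mu-2)s/\mu}\,ds=:c_*^{\mu-2}.$$

Hence $\lambda_1\sim c_*t^{-2\pi/(M-4\pi)}$, which proves Theorem 3. ∎

## References

1. K. Fujie, J. Jiang, *Global existence for a kinetic model of pattern formation with density-suppressed motilities*, J. Differential Equations 269 (2020); arXiv:2001.00144.
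2. K. Fujie, J. Jiang, *Comparison methods for a Keller–Segel-type model of pattern formations with density-suppressed motilities*, Calc. Var. PDE 60 (2021).
3. H.-Y. Jin, Z.-A. Wang, *Critical mass on the Keller–Segel system with signal-dependent motility*, Proc. Amer. Math. Soc. 148 (2020).
4. M. Burger, Ph. Laurençot, A. Trescases, *Delayed blow-up for chemotaxis models with local sensing*, J. London Math. Soc. 103 (2021).
5. K. Fujie, T. Senba, *Global existence and infinite time blow-up of classical solutions to chemotaxis systems of local sensing in higher dimensions*, arXiv:2102.12080.
6. Y. Soga, *A sufficient condition for absence of mass quantization in a chemotaxis system with local sensing*, arXiv:2505.10912.
7. T. Senba, T. Suzuki, *Time global solutions to a parabolic-elliptic system modelling chemotaxis*, Asymptot. Anal. 32 (2002).
8. H. Yin, *Ricci flow on surfaces with conical singularities*, arXiv:0901.2387.
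9. S.-Y. Hsu, *Asymptotic behaviour of solutions of the equation $u_t=\Delta\log u$ near the extinction time*, Adv. Differential Equations 8 (2003).
10. J.-B. Castéras, *A mean field type flow*, arXiv:1212.1857.
11. H. Brezis, F. Merle, Comm. PDE 16 (1991), 1223–1253; Y. Y. Li, I. Shafrir, Indiana Univ. Math. J. 43 (1994), 1255–1270.
12. W. Chen, C. Li, *Classification of solutions of some nonlinear elliptic equations*, Duke Math. J. 63 (1991).
13. L. Fontana, *Sharp borderline Sobolev inequalities on compact Riemannian manifolds*, Comment. Math. Helv. 68 (1993).
14. E. Carlen, M. Loss, *Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on $S^n$*, Geom. Funct. Anal. 2 (1992).
15. M. del Pino, J. Dolbeault, *Best constants for Gagliardo–Nirenberg inequalities and applications to nonlinear diffusions*, J. Math. Pures Appl. 81 (2002).
16. N. V. Krylov, M. V. Safonov, *A certain property of solutions of parabolic equations with measurable coefficients*, Math. USSR Izv. 16 (1981).
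17. A. Brandt, *Interior Schauder estimates for parabolic differential- (or difference-) equations via the maximum principle*, Israel J. Math. 7 (1969).
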